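# The number of k-SAT functions for all k ≤ (1/2 − c)n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the number of $k$-SAT functions of $n$ variables up to a factor $1+o(1)$, uniformly for $2\le k\le(1/2-c)n$. This proves a conjecture of Bollobás and Brightwell. It also answers a question of Balogh, Dong, Lidický, Mani and Zhao: a typical $k$-SAT function stops being unate at $k\approx0.2271n$.

## 1. Introduction

A *clause* is a conjunction of $k$ literals on distinct variables among $x_1,\dots,x_n$. A *$k$-SAT function* is a disjunction of clauses, and $G_k(n)$ denotes the number of such functions. The function is *unate* if it has such a formula in which no variable occurs with both signs. Put $N=\binom nk$. Unate formulas using all the variables define distinct functions, so for $2\le k\le n/2$ there are $(1+o(1))2^{n+N}$ unate functions.

**Previous results.** Bollobás, Brightwell and Leader [5] conjectured that $G_k(n)\sim2^{n+N}$ for fixed $k$. This was proved for $k=2$ by Allen [1], for $k=3$ by Ilinca and Kahn [10], and for $k=4$ by Dong, Mani and Zhao [8], with $k=5$ in an appendix by Mani and Yu. Balogh, Dong, Lidický, Mani and Zhao settled every fixed $k$.

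**Theorem A** ([2]). *For each fixed $k\ge2$, $G_k(n)=(1+o(1))2^{n+N}$.*

For growing $k$, the upper bound in [5] does not determine even $\log G_k(n)$ asymptotically. Bollobás and Brightwell [4] conjectured that $G_k(n)=2^{(1+o(1))N}$ whenever $k\le(1/2-c)n$. The authors of [2] record this as open and note that their method seems hard to push beyond $k$ of order $\log n$. They ask for the number of $k$-SAT functions when $k=k(n)$, and for the threshold below which such a function is typically unate.

**New results.** Logarithms are to base 2, and $H$ denotes entropy. Define
$$\lambda=\lambda(n,k)=(n-k+2)\binom n{k-1}2^{-(n-k+1)}.$$

**Theorem 1.** *Fix $c>0$. As $n\to\infty$, uniformly for $2\le k\le(1/2-c)n$,*
$$G_k(n)=(1+o(1))\,2^{\,n+\binom nk}\,e^{\lambda(n,k)}.$$

**Corollary 2.** *In the same range:*

1. *$\log G_k(n)=(1+o(1))\binom nk$, so the Bollobás–Brightwell conjecture holds.*
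2. *The proportion of $k$-SAT functions that are unate is $(1+o(1))e^{-\lambda}$. Let $\alpha\approx0.2271$ be the root of $H(\alpha)=1-\alpha$ in $(0,1/2)$, and put*
$$k^*=\alpha n-\frac{\log n}{2\log(2(1-\alpha)/\alpha)}.$$
*The proportion tends to $1$ if $k-k^*\to-\infty$, and to $0$ if $k-k^*\to+\infty$.*

The papers [2, 8, 10] count irredundant formulas, meaning those in which no clause is covered by the others. That cannot give Theorem 1. For each $(k-1)$-set $S$, take either no clause or one clause $\bar x_v\wedge\bigwedge_{i\in S}x_i$. This produces $(n-k+2)^{\binom n{k-1}}$ irredundant formulas, which is $2^{\Omega(N\log n)}$ when $k$ is linear in $n$. We therefore count functions directly.

Sections 3–5 treat $k$ linear in $n$. Section 6 deduces the remaining cases by induction on $n$. Theorem A is used only for bounded $k$.

**Borrowed ideas.** The random chain of Section 3 builds on Meshulam's bound for irredundant families of subcubes [13] and on Ellis's proof of it [9]. The query procedures of Section 4 follow the container methods of Kleitman and Winston [12] and Sapozhenko [14]. The polymer viewpoint of Section 5 is as in [11]. Projection onto fewer variables goes back to [5], and the forbidden subformulas of Section 6 generalize those in [10, §8].

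## 2. Notation and tools

A *partial assignment* is a set $Q$ of literals on distinct variables. Clauses are those of size $k$, and *points* are those of size $n$. Let $\langle Q\rangle$ be the set of points extending $Q$. We identify a function $f$ with the set of points where it equals 1. An *implicant* of $f$ is a clause $C$ with $\langle C\rangle\subseteq f$.

The *weight* of a point is its number of positive literals. A set $A\subseteq[n]$ also denotes the point whose positive variables are $A$. If $|A|=k$, then $C_A$ is the positive clause on $A$. Adjacency and distance between $k$-sets refer to the Johnson graph, in which $A\sim B$ when $|A\cap B|=k-1$. A ball of radius $j$ has at most $n^{2j}$ elements.

We use four standard facts.

**(B)** (Bollobás [3].) If $A_i\cap B_j=\emptyset$ exactly when $i=j$, then $\sum_i\binom{|A_i|+|B_i|}{|A_i|}^{-1}\le1$.

**(S)** (Shearer [7].) Give sets $J$ of coordinates weights $w_J\ge0$ so that each coordinate is covered with total weight at least $\theta$. Then every discrete random vector $X$ satisfies $\theta H(X)\le\sum_Jw_JH(X_J)$.

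**(J)** At least $n|X|(1-|X|/N)$ edges leave any set $X$ in the Johnson graph, since its Laplacian has spectral gap $n$ [6, §9.1].

**(T)** A graph of maximum degree $D$ has at most $(eD)^j$ connected $j$-sets containing a given vertex.

**Lemma 3.** *For each positive integer $b$ there is $K$ such that the following holds for large $n$. Take $m$ edges of the $n$-cube between disjoint sets $X,Y$, where $|X|\le n^b$. If $m/|X|$ and $m/|Y|$ both exceed $K$, then both are at most $n^{1/5}$.*

*Proof.* Call these ratios $d_X,d_Y$, and put $r=5b+1$ and $K=8r$. Deleting vertices of small degree leaves a nonempty subgraph with minimum degrees at least $d_X/2$ and $d_Y/2$ on the two sides. From one of its vertices in $X$ there are at least $(d_Xd_Y/16)^r$ paths of length $2r$ that flip distinct coordinates. Each endpoint is reached at most $(2r)!$ times. If $d_Xd_Y>n^{1/5}$, this contradicts $|X|\le n^b$. ∎

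## 3. Irredundant systems

**In Sections 3–5, $cn\le k\le(1/2-c)n$ and $n$ is large.** Implicit constants depend only on $c$. We write $\tilde O(x)$ for a quantity at most $x(\log n)^{O(1)}$.

### 3.1 A measure on partial assignments

A *pair* $\pi=(C,u)$ consists of a clause $C$ and a point $u\supseteq C$. Its *interval* is $[\pi]=[C,u]=\{Q:C\subseteq Q\subseteq u\}$. Put $d((C,u),(C',u'))=|C\setminus C'|+|u\setminus u'|$.

Give each partial assignment $Q$ of size $m$ the mass
$$\nu(Q)=\nu_m=\frac N{2^{m+1}\binom nm}=(n+1)N\int_0^{1/2}t^m(1-2t)^{n-m}\,dt.$$
With $q=t/(1-t)$, this becomes
$$\nu_{k+i}=\int_0^{1/2}q^i(1-q)^{n-k-i}\cdot(n+1)Nt^k(1-t)^{n-k}\,dt.\tag{1}$$
The second factor is a beta density concentrated around $k/n$. Thus, on $[C,u]$, the measure $\nu$ is a mixture of the distributions that keep each literal of $u\setminus C$ independently with probability $q$. Apart from mass $e^{-\Omega(n)}$, we have $\kappa\le q\le1-\kappa$, where $\kappa=c/2$.

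Put $\delta=c\kappa/4$. Call $Q$ *ordinary* if $|Q|\le(1-\delta)n$ and $Q$ has at most $n-k-\delta n$ negative literals.

**Lemma 4.** *Let $\pi=(C,u)$ be a pair.*

*(a) $\nu[\pi]=\theta$, where $1-e^{-\Omega(n)}\le\theta\le1$ and $\theta$ does not depend on $\pi$. For each literal of $u\setminus C$, the members of $[\pi]$ containing it have mass at least $\kappa/2$, and so do those omitting it.*

*(b) $\nu([\pi]\cap[\pi'])\le(1-\kappa)^{d(\pi,\pi')}+e^{-\Omega(n)}$ for every pair $\pi'$.*

*(c) If $Y\subseteq\langle C\rangle$, then $\nu\big(\bigcup_{y\in Y}[C,y]\big)\ge|Y|^\kappa/2$.*

*(d) If $u$ has weight at least $k-2\sqrt n$, the non-ordinary members of $[\pi]$ have mass $e^{-\Omega(n)}$.*

*Proof.* Part (a) follows from (1). For (b), a member of $[\pi]\cap[C',u']$ must contain $C'\setminus C$ and avoid $u\setminus u'$.

For (c), project $Y$ onto a $q$-random set of the variables outside $C$. By (S) and Jensen's inequality, the projection has expected size at least $|Y|^q$. Now apply (1).

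For (d), use Chernoff's bound. The size condition fails with probability $e^{-\Omega(n)}$. The point $u$ has at most $n-k+2\sqrt n$ negative literals. If it has more than $n-k-\delta n$, then at least $cn$ of them lie outside $C$, and at least $2\delta n$ of those are omitted with probability $1-e^{-\Omega(n)}$. ∎

### 3.2 Zones and the random chain

Fix a nonempty family $\mathcal Z$ of $k$-sets, the *zone*, and let $M=|\mathcal Z|$. Put $F_*=\bigcup_{A\notin\mathcal Z}\langle C_A\rangle$.

- A clause is *admissible* if all weight-$k$ points satisfying it lie in $\mathcal Z$.
- A pair $(C,u)$ is *allowed* if $C$ is admissible, $u\notin F_*$, and $u$ has weight at least $k-\sqrt n$.
- The *outer* pairs are $(C_A,A)$ for $A\notin\mathcal Z$.

A set of pairs is *irredundant* if $C\not\subseteq u'$ for any two distinct members $(C,u),(C',u')$. A *system* is an irredundant set $R$ of allowed pairs. Adding all outer pairs to a system $R$ gives an irredundant set, denoted $R^+$.

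Define a random chain $\emptyset=Q_0\subset\dots\subset Q_n$ as follows. Assign the variables in uniformly random order, with independent fair signs, except that all signs are positive once $n-k$ negative literals have appeared. An ordinary $Q$ is visited with probability $2\nu(Q)/N$. Given this visit, the order of the literals of $Q$ is uniform and the next $\lfloor\delta n\rfloor$ signs are fair.

The chain meets at most one interval of any irredundant set. It meets $[C_A,A]$ exactly when $A$ consists of the first $k$ positive variables, which has probability $1/N$. Therefore
$$\Pr(\text{the chain meets the interval of some allowed pair})\le M/N.\tag{2}$$

For an allowed pair $(C,u)$ and an ordinary $Q\in[C,u]$, consider the event that the chain visits $Q$ and its next literal is not in $u$. These events are disjoint and have probabilities $\nu(Q)/N$. Hence the chain meets $[C,u]$ with probability at least $(1-e^{-\Omega(n)})/N$.

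Say that the chain *misses* a system $R$ if it meets no interval of $R^+$. We have shown that
$$0\le N\Pr(\text{miss }R)\le M-|R|+Me^{-\Omega(n)}.\tag{3}$$
In particular, $|R|\le2M$.

### 3.3 Large systems have small boundary

The *centre* of $(C,u)$ is the point obtained from $u$ by negating the literals of $C$. Pairs with a given centre correspond to $k$-sets through the variables of $C$. We regard the set of all pairs as $2^n$ disjoint Johnson graphs, one for each centre. The pairs with centre $0$, the all-negative point, are the pairs $(C_A,A)$.

Let $R_z$ be the family of $k$-sets corresponding to the members of $R$ with centre $z$. Let $\partial R$ be the number of edges leaving $R^+$.

**Lemma 5.** *Every system $R$ satisfies $\partial R=O\big(n^2N\Pr(\text{miss }R)\big)$.*

*Proof.* Consider an edge from $(C,u)\in R^+$ to $\pi\notin R^+$. There are literals $a\in C$ and $\bar b\in u\setminus C$ such that $\pi$ has clause $C-a+b$, and its point is obtained from $u$ by negating $a$ and $\bar b$. Let $E=u\setminus(C\cup\{\bar b\})$. For $P\subseteq E$, put $Q_P=(C-a+b)\cup P\in[\pi]$.

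For each $(C',u')\in R^+$ whose interval contains some $Q_P$, set $A'=C'\cap E$ and $B'=E\setminus u'$. Its interval contains $Q_P$ exactly when $A'\subseteq P\subseteq E\setminus B'$. By irredundance, the pairs $(A',B')$ satisfy the hypothesis of (B).

We cannot have $A'=B'=\emptyset$. That would force $C'=C-a+b$, and then either $(C',u')=\pi$ or $u'\supseteq C$, both of which are impossible.

A binomial distribution with at least one trial has no atom larger than $\max(q,1-q)$. So, for $\kappa\le q\le1-\kappa$, (B) gives
$$\sum q^{|A'|}(1-q)^{|B'|}\le1-\kappa.$$
By (1) and Lemma 4(d), the ordinary $Q_P$ lying in no interval of $R^+$ have mass at least $\kappa^2/2$.

For each such $Q_P$, consider the event that the chain visits $Q_P$ with $b$ as its last literal, and that the next literal is $a$. This has probability at least $\nu(Q_P)/(Nn^2)$. On this event the chain misses $R$. Indeed, its earlier members lie in $u-a$, so contain no clause of $R^+$. Its later members contain $C+b$, so lie in no point of $R^+$.

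A chain belongs to at most two of these events, over all boundary edges. To see this, let $m=|Q_P|$. The chain first contains a clause of $R^+$ at time $m$ or $m+1$. Given $m$, we know $a$ and $b$, and $C$ is the only clause of $R^+$ inside $Q_{m+1}-b$. Summing the probabilities proves the lemma. ∎

## 4. The main counting theorem

Let $\mathcal F(\mathcal Z)$ be the class of functions that are unions of $F_*$ with subcubes of admissible clauses. For $f\in\mathcal F(\mathcal Z)$, an *$f$-system* is a system $R$ such that, for every $(C,u)\in R$:

- $\langle C\rangle\setminus\{u\}\subseteq f$;
- $u$ satisfies no admissible implicant of $f$ other than, possibly, $C$.

Define $W(f)=M-\max|R|$, where the maximum is over $f$-systems.

**Theorem 6.** *There is a constant $B$ such that, for every zone and every $w\ge\max(n,Mn^{-25})$,*
$$\#\{f\in\mathcal F(\mathcal Z):W(f)\ge w\}\le2^{M-w/(\log n)^B}.$$

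Throughout the proof put $\xi=Mn^{-27}$.

### 4.1 Containers

A *container* consists of a set of points $F\supseteq F_*$ and a set $\mathcal K$ of admissible clauses, none of which has its subcube inside $F$. A function $f\in\mathcal F(\mathcal Z)$ *belongs* to it if $F\subseteq f$ and $\mathcal K$ contains every admissible implicant of $f$ whose subcube is not inside $F$. Such an $f$ is determined by which members of $\mathcal K$ are implicants.

Write $Y(Q)=\langle Q\rangle\setminus F$. The *pairs of the container* are the $(C,u)$ with $C\in\mathcal K$ and $u\in Y(C)$. Let $U$ be the set of points in these pairs. The *degree* of $u\in U$ is the number of its pairs. The union of the intervals of all the pairs is
$$\mathcal Q=\{Q:Q\text{ contains a member of }\mathcal K\text{ and }Y(Q)\ne\emptyset\}.$$
A chain that leaves $\mathcal Q$ never returns to it.

We refine a container by two kinds of *query*.

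- **Query $u\in U$.** If $u\in f$, add it to $F$. Otherwise *record* $u$ and delete from $\mathcal K$ all clauses it satisfies.
- **Query $C\in\mathcal K$.** If $C$ is an implicant, *record* it and add $\langle C\rangle$ to $F$. Otherwise delete it from $\mathcal K$.

Clauses with $Y(C)=\emptyset$ are always discarded. Queries preserve the membership of $f$, and can only shrink $\mathcal K$, $U$ and $\mathcal Q$. The run of a deterministic query procedure is determined by its set of recorded items.

**Lemma 7.** *There are $2^{O(\xi)}$ containers covering $\mathcal F(\mathcal Z)$, and there is $s=\tilde O(1)$, such that each container has the following properties.*

*(a) All its pairs are allowed, and there are at most $M2^{\tilde O(1)}$ of them. Every $C\in\mathcal K$ has $|Y(C)|\le2^{\tilde O(1)}$.*

*(b) Call $Q\in\mathcal Q$ **tame** if it is ordinary and $d(\pi,\pi')\le s$ for all pairs $\pi,\pi'$ of the container whose intervals contain $Q$. The non-tame members of $\mathcal Q$ have mass at most $\xi/n$.*

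These properties persist under queries.

*Proof.* We first deal with points of weight less than $k-\sqrt n$, adapting an argument of Ellis [9]. Choose a minimal family of admissible implicants covering all such points of $f$. Each member $C$ covers one such point that no other member covers. Regard this point as a set $D_C\subseteq[n]$, of size $k-j_C$ with $j_C>\sqrt n$. Let $S_C$ be the set of positive variables of $C$.

Fix $A\in\mathcal Z$, and consider the members $C$ for which $A$ satisfies $C$ and $D_C\subseteq A$. The pairs $(S_C,A\setminus D_C)$ satisfy the hypothesis of (B). Summing (B) over $A$ gives
$$M\ge\sum_C\binom{n-2k+|S_C|+j_C}{j_C}\Big/\binom{|S_C|+j_C}{j_C}\ge\sum_C\Big(\frac{n-k}k\Big)^{j_C},$$
where we used $|S_C|+j_C\le k$. So the family has size $Me^{-\Omega(\sqrt n)}$.

Let $F$ be the union of its subcubes with $F_*$. Let $\mathcal K$ consist of the admissible clauses $C$ for which $Y(C)$ is nonempty and has no point of weight less than $k-\sqrt n$. Then $f$ belongs to this container, and all its pairs are allowed. By (2), the ordinary part of $\mathcal Q$ has mass at most $nM$.

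We need a packing observation. Let $2\le K\le2^{\tilde O(1)}$. Since only $n^{O(j)}$ pairs are within distance $j$ of a given pair, there is a bound $g(K)=n^{O(\log K)}$ such that any $g(K)$ allowed pairs include $2K$ whose intervals pairwise intersect in mass at most $1/(8K)$, by Lemma 4(b). The ordinary part of the union of these intervals then has mass at least $K$.

Put $K_1=g(n^{30})$. While some implicant $C\in\mathcal K$ has $|Y(C)|>K_1$, add its subcube to $F$. Each step removes ordinary mass at least $n^{30}$ from $\mathcal Q$, so there are at most $Mn^{-29}$ steps. Then delete all remaining clauses with $|Y(C)|>K_1$.

For $u\in U$, let $\omega(u)$ be the mass of the ordinary $Q\in\mathcal Q$ with $Q\subseteq u$. Now $\sum_u\omega(u)\le K_1nM$, so $|U|\le2K_1nM$. By the packing observation, at most $Mn^{-29}$ points have degree greater than $K_2=g(n^{30}K_1)$. Query these points, skipping any that have already left $U$. This proves (a). Each step so far can be described with $O(n)$ bits, so there are $2^{O(\xi)}$ outcomes.

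Finally, if the intervals of two pairs $(C,u),(C',u')$ of the container meet, then $u'\in Y(C)$ and $C'\subseteq u$. So each interval meets at most $K_1K_2$ others. Part (b) follows from Lemma 4(b,d) by taking $s$ to be a large enough power of $\log n$. ∎

Choose $\tau=\tilde O(1)$, with $\tau\ge1$, so that each of these containers satisfies
$$\sum_{T\subseteq U\cup\mathcal K}2^{-\tau|T|}=(1+2^{-\tau})^{|U|+|\mathcal K|}\le2^\xi.\tag{4}$$
Call a refinement of one of them *stable* if, for every possible query, the answer that records the item would decrease $\nu(\mathcal Q)$ by less than $2\tau$.

### 4.2 Counting in a stable container

Call a pair $(C,u)$ of a container *isolated* if $Y(C)=\{u\}$ and $u$ has degree one. The isolated pairs form an $f$-system for every $f$ belonging to the container.

**Lemma 8.** *There is $\eta\in(0,1/2]$ with $1/\eta=\tilde O(1)$ such that the following holds. If a stable container has $\nu(\mathcal Q)\le2M$ and has $r$ isolated pairs, then the logarithm of the number of functions belonging to it is at most*
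$$(1-\eta)\nu(\mathcal Q)+\eta r+O(\xi).$$

*Proof.* Stability and Lemma 4(c) give $|Y(Q)|=\tilde O(1)$ for every $Q\in\mathcal Q$. Stability also gives
$$\nu\{Q\in\mathcal Q:Q\subseteq u\}<2\tau\qquad(u\in U).\tag{5}$$

Let $f$ be uniform among the functions belonging to the container, and let $X_Q$ indicate that $\langle Q\rangle\subseteq f$. For $I\subseteq[n]$, let $X_I$ be the vector of those $X_Q$ for which $Q\in\mathcal Q$ has variable set $I$. This vector determines which clauses of $\mathcal K$ with variables in $I$ are implicants. Since $\sum_{I\supseteq A}\nu_{|I|}=\theta$ for each $k$-set $A$, (S) gives
$$\theta H(f)\le\sum_I\nu_{|I|}H(X_I)\le\nu(\mathcal Q).\tag{6}$$
Set $\Delta=\nu(\mathcal Q)-\theta H(f)+\xi$. We show that only $\tilde O(\Delta)$ points of $U$ fail to lie in isolated pairs.

*Bad assignments.* Call $Q\in\mathcal Q$ *biased* if $|\Pr(X_Q=1)-1/2|>0.01$. Call two distinct unbiased members $Q,Q'$ on the same variable set *linked* if $\Pr(X_Q=X_{Q'}=1)\ge0.49$. Then $\Pr(X_Q\ne X_{Q'})\le0.04$, so $H(X_Q\mid X_{Q'})<1/4$. Call $Q$ *bad* if it is biased or linked to something.

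Reveal $X_I$ along a spanning forest of the graph of links. This shows that $H(X_I)$ falls short of the number of its coordinates by at least a constant times the number of bad ones. By (6), the bad assignments have mass $O(\Delta)$. The definitions also give:

$(*)$ If $Q,Q',Q''\in\mathcal Q$, where $Q'\ne Q''$ have the same variable set and $X_Q\le X_{Q'}X_{Q''}$, then one of $Q,Q',Q''$ is bad.

*Assignments with several extensions.* Let $\mathcal Q_2=\{Q\in\mathcal Q:|Y(Q)|\ge2\}$. For each $Q\in\mathcal Q_2$, choose a literal $\ell$ on a new variable with $Q+\ell,\ Q+\bar\ell\in\mathcal Q$. By $(*)$, one of these three assignments is bad, and we charge $Q$ to it. Note that $\nu_m=O(\nu_{m+1})$ for $k\le m<n$.

A tame $Q'$ receives only $\tilde O(1)$ charges. To prove this, fix a pair $(C,u)$ of the container with $Q'\in[C,u]$, and consider the literals $\ell$ for which $Q'-\ell$ is charged to $Q'$.

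- If $\ell\notin C$, then $Q'-\ell+\bar\ell$ extends to a point of $Y(C)$. Distinct literals give distinct points, so there are $\tilde O(1)$ such $\ell$.
- If $\ell\in C$, choose $C_\ell\in\mathcal K$ inside $Q'-\ell$. The members of $[C_\ell,u]$ omitting $\ell$ have mass at least $\kappa/2$. By tameness each of them omits at most $s$ literals of $C$, so it arises for at most $s$ values of $\ell$. By (5), there are $\tilde O(1)$ such $\ell$.

Any assignment receives at most $n+1$ charges. Lemma 7(b) now gives $\nu(\mathcal Q_2)=\tilde O(\Delta)$.

*Points of degree at least two.* By Lemma 4(a), the mass in (5) is at least $\theta+\kappa/2$ for such a point. Let $U'$ be the set of $u$ with $\nu\{Q\in\mathcal Q:Y(Q)=\{u\}\}\ge\theta+\kappa/4$. Conditioning on $f\cap U'$ determines $X_Q$ for all those $Q$. Applying (S) conditionally gives
$$\theta H(f)\le\theta|U'|+\nu(\mathcal Q)-(\theta+\kappa/4)|U'|,$$
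so $|U'|=O(\Delta)$. Every other point of degree at least two extends members of $\mathcal Q_2$ of total mass at least $\kappa/4$. There are therefore $\tilde O(\Delta)$ such points.

*Other non-isolated points.* Suppose that $u$ has degree one, with clause $C$, and choose another point $u'\in Y(C)$. Each $u'$ is chosen for only $\tilde O(1)$ points $u$. Indeed, recording $u'$ would remove all the corresponding intervals $[C,u]$ from $\mathcal Q$, and each assignment lies in $\tilde O(1)$ of them.

The $Q\in[C,u]$ with $Q\not\subseteq u'$ have mass at least $\kappa/2$. For each of them, let $Q'\in\mathcal Q$ be the restriction of $u'$ to the variables of $Q$. If $X_Q=1$, then $u\in f$, so $C$ is an implicant and $X_{Q'}=1$. By $(*)$, one of $Q,Q'$ is bad. Each bad assignment arises in this way $\tilde O(1)$ times, so there are $\tilde O(\Delta)$ such points $u$.

By (5), we conclude that $\nu(\mathcal Q)\le r+\tilde O(\Delta)$. Thus $\Delta\ge\eta(\nu(\mathcal Q)-r)$ for a suitable $\eta$. Substitute this into the definition of $\Delta$ and use $\theta\ge1-e^{-\Omega(n)}$. ∎

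### 4.3 Proof of Theorem 6

Fix an integer $W$ with $w\le W\le M$. We count the functions with $W(f)=W$. For each of them, choose a container from Lemma 7 and an $f$-system $R$ of size $M-W$. By (3) and Lemma 5, $\partial R=O(n^2W)$.

**Step 1: approximate $R$.** We find a set of pairs $\tilde R$ with $|R\triangle\tilde R|=\tilde O(W)$, chosen from a list of $2^{O(\xi)}$ sets depending only on $\mathcal Z$.

The *sphere* of a pair consists of the $\sigma=\Theta(n^{30})$ pairs at distance exactly 15 from it in its Johnson graph. Averaging over geodesics shows that there are $O(W\sigma)$ ways to choose a member of $R^+$ and a non-member in its sphere.

Select each member of $R$ independently with probability $(\log n)^2/\sigma$. Let $\tilde R$ consist of the non-outer pairs whose sphere contains a selected pair or is at least one quarter outer. The preceding count gives $\mathbb E|\tilde R\setminus R|=\tilde O(W)$.

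All but $O(W)$ members of $R$ have at least half of their sphere in $R^+$. Each of these is omitted from $\tilde R$ with probability at most $e^{-(\log n)^2/4}$. By Markov's inequality, some selection of $\tilde O(Mn^{-30})$ pairs works. There are at most $4^n$ pairs, so there are $2^{O(\xi)}$ such selections.

Given the container and $\tilde R$, the remaining steps form a deterministic query procedure. Choices are made using a fixed order.

**Step 2: use the approximation.** Put $L=n^{\kappa/3}$. Initially all pairs of $\tilde R$ are *live*. As long as possible, query either a point of $U$ that satisfies the clauses of at least $L$ live pairs, or a clause of $\mathcal K$ that is satisfied by the points of at least $L$ live pairs. If the item is recorded, those pairs cease to be live.

Because $R$ is an $f$-system, each recorded item removes at most one pair of $R$. So $\tilde O(W/L)$ items are recorded. The set $R'$ of pairs of $R$ that are still live satisfies
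$$M-|R'|=\tilde O(W).\tag{7}$$

Let $\mathcal Q'$ be $\mathcal Q$ minus the intervals of $R'$. For every ordinary $Q\in\mathcal Q'$, now and after further queries,
$$\Pr(\text{miss }R'\mid\text{visit }Q)\ge1-O(L/n).\tag{8}$$
Indeed, a chain visiting $Q$ meets no outer interval. There are two ways for it to meet $[C,u]$ with $(C,u)\in R'$.

- It meets $[C,u]$ before $Q$. Then $C\subseteq Q$, which holds for fewer than $L$ live pairs. Also $Q\not\subseteq u$, and a fixed literal of $Q\setminus u$ must come after all of $C$. This has probability $1/(k+1)$.
- It meets $[C,u]$ after $Q$. Then $Q\subseteq u$, which holds for fewer than $L$ live pairs. A fixed literal of $C\setminus Q$ must come before every literal outside $u$. In each of the next $\delta n/2$ steps, that literal has probability $O(1/n)$, while a literal outside $u$ has probability $1/2$. So this event has probability $O(1/n)$.

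This proves (8).

After first visiting an ordinary member of $\mathcal Q$, the chain stays in $\mathcal Q$ for $j\le\delta n$ more steps with probability at most $2^{\tilde O(1)-j}$, by Lemma 7(a). Sum (8), using (2) and Lemma 7(b), to get
$$\nu(\mathcal Q')\le jN\Pr(\text{miss }R')+nM2^{\tilde O(1)-j}+\xi.$$
With a suitable $j=\tilde O(1)$, (3) and (7) give $\nu(\mathcal Q')=\tilde O(W)$.

**Step 3: reduce the mass to almost $M$.** As long as possible, query a clause $C$ for which $\bigcup_{u\in Y(C)}[C,u]$ has mass at least $2L$. Less than $L$ of this mass lies in intervals of $R'$. Each recorded clause therefore decreases $\nu(\mathcal Q')$ by at least $L$, so again $\tilde O(W/L)$ items are recorded.

Afterwards, Lemma 4(c) gives $|Y(C)|=O(n^{1/3})$ for all $C\in\mathcal K$. For tame $Q$, the points of $Y(Q)$ therefore agree outside $\tilde O(n^{1/3})$ variables. From such a $Q$, the chain leaves $\mathcal Q$ at the next step with probability at least $1/2-O(n^{-1/2})$.

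The chain leaves $\mathcal Q$ at most once. Together with (8), this gives
$$(1-O(n^{-1/2}))\,\nu\{Q\in\mathcal Q':Q\text{ tame}\}\le N\Pr(\text{miss }R')\le M-|R'|+\xi.$$
By (7),
$$\nu(\mathcal Q)\le|R'|+\nu(\mathcal Q')\le M+Wn^{-1/3}.\tag{9}$$

**Step 4: stabilize and count.** Query items that violate stability until the container is stable. Let $T$ be the set of items recorded in Steps 2–4, and let $t$ be the number recorded in Step 4. Then $|T|\le t+\tilde O(W/L)$.

By (9), the final container has $\nu(\mathcal Q)\le M+Wn^{-1/3}-2\tau t$. It has at most $M-W$ isolated pairs, since they form an $f$-system. By Lemma 8, the logarithm of the number of functions belonging to it is at most
$$M-\eta W+Wn^{-1/3}-\tau t+O(\xi)\le M-\eta W/2-\tau|T|.$$

The initial container, $\tilde R$ and $T$ determine the final container. Summing with (4) gives at most $2^{M-\eta W/3}$ functions with $W(f)=W$. Summing over $W\ge w\ge n$ proves Theorem 6. ∎

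## 5. Theorem 1 for linear $k$

From now on we regard points as subsets of $[n]$. A point is *low* if its weight is less than $k$.

### 5.1 Defects and polymers

The *block* of a $(k-1)$-set is the family of its $k$-supersets. The *block* of a $(k+1)$-set is the family of its $k$-subsets. For a $k$-SAT function $f$, make the following definitions.

- $\mathcal D(f)$ is the union of the blocks of the $(k-1)$-sets in $f$.
- $\mathcal P(f)$ is the family of $k$-sets in $f$ but not in $\mathcal D(f)$.
- A *hole* is a $(k+1)$-set containing no member of $\mathcal P(f)$.
- $\Gamma(f)$ is the smallest family that contains $\mathcal D(f)$ and contains the block of a hole whenever it meets that block.

Note that $\Gamma(f)\cap\mathcal P(f)=\emptyset$. Call an implicant a *defect* if all its weight-$k$ points lie in $\mathcal D(f)$. Every non-positive implicant is a defect. The implicants that are not defects are exactly the $C_A$ with $A\in\mathcal P(f)$.

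Call a $k$-set *clean* if it satisfies no non-positive implicant and all its proper supersets lie in $f$.

**Lemma 9.** *For every $A\in\Gamma(f)$ there is a block contained in $\Gamma(f)$ that lies within distance 2 of $A$ and has at least $cn$ members that are not clean.*

*Proof.* A $(k-1)$-set in $f$ satisfies a non-positive implicant, and so do at least $n-2k$ members of its block. This settles the case in which $A$ is within distance 1 of $\mathcal D(f)$.

Otherwise $A$ lies in the block of a hole $x$, and that block avoids $\mathcal D(f)$. No $k$-subset of $x$ is then in $f$. Hence $x\notin f$, and no member of its block is clean. ∎

**Lemma 10.** *All but at most $2^{N-Nn^{-26}}$ of the $k$-SAT functions satisfy $|\Gamma(f)|\le Nn^{-15}$ after negating a suitable set of variables.*

*Proof.* Apply Theorem 6 with $\mathcal Z$ the family of all $k$-sets. Apart from the stated exceptions, $f$ has an $f$-system $R$ with $|R|\ge N-Nn^{-25}$. By (3), Lemma 5 and (J),
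$$\sum_z|R_z|(1-|R_z|/N)=O(Nn^{-24}).$$
So some $z$ has $|R_z|\ge N-O(Nn^{-24})$. Negate variables to move $z$ to $0$. The members of $R_z$ become clean, and Lemma 9 gives $|\Gamma(f)|=O(Nn^{-20})$. ∎

Join two members of $\Gamma(f)$ when their distance is at most 2, and call the components *clusters*. For a cluster $\Gamma$, let $\Gamma^+$ consist of the $k$-sets within distance 1 of $\Gamma$. These families are disjoint for distinct clusters. The weight-$k$ points of a clause form a nonempty connected family, so each defect belongs to one cluster.

The *polymer* of $f$ at $\Gamma$ is the function $\gamma$ defined by the defects belonging to $\Gamma$ and the clauses $C_A$ with $A\in\mathcal P(f)\cap\Gamma^+$. Call a point *inner* if it has weight at least $k$ and all its $k$-subsets lie in $\Gamma$.

**Lemma 11.** *The polymer $\gamma$ is determined by $\Gamma$, by $\mathcal P(f)\cap\Gamma^+$, and by its values at low and inner points. For a family $\mathcal P'$ of $k$-sets outside $\Gamma^+$, let $g=\gamma\cup\bigcup_{A\in\mathcal P'}\langle C_A\rangle$. Then $\Gamma(g)=\Gamma$, and the map $(\gamma,\mathcal P')\mapsto g$ is injective.*

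*Proof.* Suppose that $x$ is neither low nor inner and satisfies a defect belonging to $\Gamma$. Then $x$ has a $k$-subset in $\Gamma$ and one outside $\Gamma$, and we may take them to be adjacent. Their union is not a hole, so $x$ contains a member of $\mathcal P(f)\cap\Gamma^+$. This proves the first assertion.

We have $\mathcal D(g)=\mathcal D(f)\cap\Gamma$ and $\mathcal P(g)=(\mathcal P(f)\cap\Gamma^+)\cup\mathcal P'$. Thus $f$ and $g$ have the same holes among the $(k+1)$-sets whose blocks meet $\Gamma$, and so $\Gamma(g)=\Gamma$. Finally, $g$ agrees with $\gamma$ at low and inner points. Hence $g$ determines $\gamma$ and $\mathcal P'$. ∎

In particular, $\gamma$ determines $\Gamma$. Give $\gamma$ the weight $\mu(\gamma)=2^{-|\Gamma^+|}$. For each $\Gamma$, fix a maximal subfamily $\mathcal T$ with pairwise distances at least 7, and put $\rho(\gamma)=|\mathcal T|$. Then $|\Gamma|\le\rho(\gamma)n^{12}$.

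**Lemma 12.** *Summing over all polymers with $|\Gamma|\le Nn^{-15}$,*
$$\sum_\gamma\mu(\gamma)\le\lambda+o(1),\qquad\sum_\gamma2^{\rho(\gamma)}\mu(\gamma)\le2\lambda+o(1).$$

*Proof.* **Polymers with $\rho\ge n$.** The family $\mathcal T$ is connected under distance at most 14. By (T), it has at most $Nn^{O(\rho)}$ possible values of size $\rho$. Fix one, and let $\mathcal Z$ consist of the $k$-sets within distance 7 of it. Then $\Gamma^+\subseteq\mathcal Z$ and $M\le\rho n^{14}\le N/n$.

In Lemma 11, let $\mathcal P'$ contain every $k$-set outside $\mathcal Z$ and be otherwise arbitrary. Each polymer with this $\mathcal T$ gives $2^M\mu(\gamma)$ functions $g\in\mathcal F(\mathcal Z)$, and all these functions are distinct. We claim that each has $W(g)=\Omega(\rho n)$.

Take a largest $g$-system $R$, and put $W'=W(g)+\rho$. Since $Me^{-\Omega(n)}\le\rho$, (3) and Lemma 5 give $\partial R=O(n^2W')$. Every $R_z$ has size at most $2M\le N/2$. By (J), the family $\mathcal N=\mathcal Z\setminus R_0$ therefore satisfies
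$$|\mathcal N|=W(g)+\sum_{z\ne0}|R_z|=O(nW').$$

All non-positive implicants of $g$ are admissible, so the members of $R_0$ are clean. Apply Lemma 9 to the members of $\mathcal T$. This gives $\rho$ blocks with disjoint neighbourhoods, each containing at least $cn$ members of $\mathcal N$. In each block, these members send $\Omega(n^3)$ edges out of the block. A $k$-set outside a block has at most two neighbours in it. Each of these edges either ends in $\mathcal N$ or is counted by $\partial R$. Hence
$$\Omega(\rho n^3)\le\partial R+2|\mathcal N|=O(n^2W'),$$
which proves the claim.

By Theorem 6, the polymers with a given $\mathcal T$ have total weight at most $2^{-\Omega(\rho n/(\log n)^B)}$. Multiply by $2^\rho Nn^{O(\rho)}$ and sum over $\rho\ge n$. The result is $o(1)$.

**Polymers with $\rho<n$.** Here $|\Gamma|\le n^{13}$. The family $\Gamma$ is the union of the blocks of the $(k-1)$-sets in $\gamma$ and the blocks of the inner $(k+1)$-sets. Let $\beta$ be the number of these blocks, so $\rho\le\beta$. Lemma 3 gives $|\Gamma|=\Omega(\beta n)$.

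Each low point of $\gamma$ has at least $n-2k$ upper neighbours in $\gamma$. Each inner point of weight greater than $k$ has all its lower neighbours inner. By Lemma 3, the number of points of either kind drops by a factor $\Omega(n)$ with each further level away from $k$. Thus there are $O(\beta)$ such points outside level $k$, all within $O(1)$ levels of it.

It follows that every defect has $O(1)$ negative literals. So the block of each $(k-1)$-set in $\gamma$ has only $O(1)$ members outside $\gamma$. The members of $\Gamma$ in no such block are outside $\gamma$.

The $\beta$ sets defining the blocks are connected under Hamming distance at most 6. By (T), they can be chosen in $Nn^{O(\beta)}$ ways. By the last two paragraphs, the values of $\gamma$ at low and inner points can then be chosen in $n^{O(\beta)}$ ways. There are at most $2^{|\Gamma^+\setminus\Gamma|}$ choices for $\mathcal P(f)\cap\Gamma^+$.

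If $\beta\ge2$, then $|\Gamma|\ge(n-k+1)+(k+1)-2=n$. These polymers therefore contribute at most
$$\sum_{\beta\ge2}Nn^{O(\beta)}2^{-\max(n,\Omega(\beta n))}=o(1)$$
to either sum, because $N\le2^{(1-\Omega(1))n}$.

If $\beta=1$, then $\rho=1$ and $\Gamma$ is the block of a $(k-1)$-set $S$. This set is the only low point of $\gamma$, and at most one member of its block is outside $\gamma$. That leaves $n-k+2$ possibilities for each $S$. Since $|\Gamma|=n-k+1$, the total weight is at most $\lambda$. ∎

### 5.2 The upper bound

A function is determined by its polymers and by the part of $\mathcal P(f)$ outside the disjoint families $\Gamma^+$. Hence
$$\#\{f:|\Gamma(f)|\le Nn^{-15}\}\le2^N\prod_\gamma(1+\mu(\gamma))\le2^Ne^{\lambda+o(1)}.$$
By Lemma 10, $G_k(n)\le(1+o(1))2^{n+N}e^\lambda$.

We also need a tail bound. If $k\le n/10$, then $\lambda=o(1)$. The same product with weights $2^{\rho(\gamma)}\mu(\gamma)$ shows that at most $2^{N+1-n^4}$ of these functions have $\sum\rho(\gamma)>n^4$, where the sum is over the polymers of $f$. The others have $|\Gamma(f)|\le n^{16}$. Double counting shows that $f$ has at most $|\mathcal D(f)|$ points of weight $k-1$. Thus we obtain:

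**Lemma 13.** *If $cn\le k\le n/10$, then all but at most $2^{N+n+2-n^4}$ of the $k$-SAT functions have at most $n^{16}$ points of weight $k-1$ after negating suitable variables.*

### 5.3 The lower bound

Let $y=(n-k+2)2^{-(n-k+1)}$ and $N_1=\binom n{k-1}$. Then $\lambda=N_1y$ and $n^2N_1y^2=o(1)$.

Choose a family $\mathcal S$ by including each $(k-1)$-set independently with probability $y/(1+y)$. With probability $1-o(1)$, its blocks are disjoint and $|\mathcal S|\le N/n^3$. Assume that this happens.

For each $S\in\mathcal S$, choose uniformly one of the $n-k+2$ terms
$$\bigwedge_{i\in S}x_i\qquad\text{or}\qquad\bar x_v\wedge\bigwedge_{i\in S}x_i\quad(v\notin S).$$
The first is a disjunction of two clauses. Also include $C_A$ with probability $1/2$ for each $A$ outside the blocks. Let $f$ be the disjunction of everything chosen.

Every outcome has probability $2^{-N}(1+y)^{-N_1}=(1+o(1))2^{-N}e^{-\lambda}$. The values of $f$ on levels $k-1$ and $k$ determine the outcome.

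The function $f$ has at most $n|\mathcal S|\le N/n^2$ non-positive implicants. With probability $1-o(1)$, every variable occurs in at least $cN/4$ positive implicants. So there are $(1-o(1))2^Ne^\lambda$ functions in which every variable occurs positively in more implicants than it occurs negatively. Negating sets of variables turns them into $(1-o(1))2^{n+N}e^\lambda$ distinct functions.

This proves Theorem 1 for $cn\le k\le(1/2-c)n$.

## 6. Smaller ratios $k/n$

For $z\subseteq[n]$, call a clause *$z$-positive* if it becomes positive when the variables in $z$ are negated. Let $\varphi_z(f)$ be the number of $k$-sets of variables that support an implicant of $f$ which is not $z$-positive. We write $0$ for $z=\emptyset$.

Call $f$ *tidy with centre $z$* if both of the following hold:

- $\varphi_z(f)\le n^{50}$;
- for any two distinct variables $v,v'$, more than $n^{50}$ of its $z$-positive implicants involve $v$ but not $v'$.

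For large $n\ge10k$,
$$f\text{ has at most }n^{16}\text{ points of weight }k-1\ \Longrightarrow\ \varphi_0(f)\le n^{50}.\tag{10}$$
Indeed, an implicant with $j\ge1$ negative literals has $\binom{n-k}{j-1}$ points of weight $k-1$, so $j\le17$. It is specified by one such point and $2j-1$ variables.

**Lemma 14.** *There are absolute constants $\varepsilon\in(0,1/10)$ and $k_0$ such that the following holds for $k\ge k_0$ and $n\ge k/\varepsilon$. Among the $k$-SAT functions with $\varphi_0(f)\le n^{52}$:*

*(a) at most $2^{N-\sqrt n}$ have $\varphi_0(f)>0$;*

*(b) at most $2^{N-n^4}$ are not tidy with centre $0$.*

*Proof.* Implicit constants in this proof are absolute. Represent $f$ by an irredundant formula. Let $\mathcal P$ be the family of $k$-sets giving its positive clauses, and let $\mathcal B$ be the set of its other clauses. Write a clause as $(S,T)$, where $S$ and $T$ are its positive and negative variables. For each $\mathcal B$, we bound the probability that a uniformly random $\mathcal P$ gives an irredundant formula.

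*Step 1: clauses with many negative literals.* Let $(S,T)\in\mathcal B$ and $j=|T|$. For a $j$-set $J$ disjoint from $S\cup T$, consider the event
$$S\cup J\in\mathcal P,\quad\text{and for every }v\in T\text{ some }a\in J\text{ has }(S\cup J)-a+v\in\mathcal P.$$
It makes $C_{S\cup J}$ redundant, and has probability $\frac12(1-2^{-j})^j\ge\frac14$.

Sets $J$ with the same sum modulo $n$ share no $(j-1)$-subset. So we can choose at least $\binom{n-k}j/n$ of these events that depend on disjoint families of $k$-sets. Two clauses on the same variables that differ in at least three signs also give events depending on disjoint families.

Suppose that some clause of $\mathcal B$ has at least 112 negative literals. Let $p\ge1$ be the largest number of clauses of $\mathcal B$ that share a variable set and have at least 58 negative literals. At least $p/n^2$ of those pairwise differ in three or more signs. The probability of irredundance is therefore at most $2^{-\Omega(n^{111}+pn^{55})}$.

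There are $2^{O(n^{110}+pn^{53})}$ choices of $\mathcal B$ with this value of $p$. Summing over $p$, these formulas number at most $2^{N-n^5}$. Discard them. Only $2^{n^{O(1)}}$ choices of $\mathcal B$ remain, and each covers $n^{O(1)}$ low points.

*Step 2: atypical positive parts.* Discard the formula if some set of size $k+\lceil\sqrt n\rceil$ contains no member of $\mathcal P$. Also discard it if, for some $v\ne v'$, at most $n^{50}$ members of $\mathcal P$ contain $v$ but not $v'$. These events have total probability at most
$$2^{\,n-\binom{k+\lceil\sqrt n\rceil}k}+2^{\,n^{52}-\binom{n-2}{k-1}}.$$
If $k_0$ is large, we discard at most $2^{N-n^5}$ further formulas.

*Step 3: counting $\mathcal B$.* Suppose that $\mathcal B\ne\emptyset$. Let $X_j$ be the set of points of $f$ of weight $k-j$, and put $t=|X_1|\ge1$. Every low point of $f$ has at least $n-2k$ upper neighbours in $f$. Lemma 3 therefore gives $|X_j|=O(tn^{1-j})$.

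Fix $S\in X_j$. Each clause $(S,T)\in\mathcal B$ is satisfied by a point $S\cup E_T$ that satisfies no other clause of the formula. By Step 2 we may take $|E_T|=O(\sqrt n)$. Applying (B) to the pairs $(T,E_T)$ shows that there are $O(n^{j/2})$ such clauses. Hence $|\mathcal B|=O(t\sqrt n)$.

Each clause of $\mathcal B$ is specified by a member of $X_1$ and $O(1)$ variables. So, given $t$, the number of possible $\mathcal B$ is at most
$$2^{\,t\log N+O(t\sqrt n\log n)}.\tag{11}$$

*Step 4: counting $\mathcal P$.* For each $S\in X_1$, fix a clause of $\mathcal B$ satisfied by $S$, and let $T(S)$ be its set of negative variables. A *star* is a family
$$\{S\}\cup\{S-a+v:v\in T(S)\},\qquad a\in S.$$
It has at most 112 members. A *lift* of this star is obtained by adding one element $b\notin S\cup T(S)$ to every member. No lift is contained in $\mathcal P$, since otherwise $C_{S+b}$ would be redundant.

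Let $\mathcal W$ be the union of a maximal collection of disjoint stars. Put $D=1$ if $k\ge\sqrt n$, and $D=n^{1/5}$ otherwise. We claim that $|\mathcal W|=\Omega(t/D)$. We may assume that $|X_1\setminus\mathcal W|\ge t/2$. By maximality, each $(k-2)$-subset of a member of $X_1\setminus\mathcal W$ lies in a member of $\mathcal W$. So the graph between $X_1\setminus\mathcal W$ and these subsets has average degree $k-1$ on one side and at least $t/(2|\mathcal W|)$ on the other. For large $k_0$, Lemma 3 proves the claim.

Next take a maximal collection of disjoint lifts of the chosen stars, with union $\mathcal W'$. Every lift of a chosen star meets $\mathcal W'$, so there are $\Omega(n|\mathcal W|)$ cube edges between $\mathcal W$ and $\mathcal W'$. Lemma 3 gives $|\mathcal W'|=\Omega(n|\mathcal W|)$. Thus there are $\Omega(tn/D)$ disjoint lifts, and the probability of irredundance is at most $2^{-\Omega(tn/D)}$.

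If $k\ge\sqrt n$, use $\log N\le H(\varepsilon)n$ and choose $\varepsilon$ small. Otherwise use $\log N\le\sqrt n\log n$. In both cases, (11) shows that at most $2^{N-tn^{3/4}}$ remaining formulas have a given $t\ge1$.

Summing over $t\ge1$ proves (a). Summing over $t>n^{16}$, and using (10) and Step 2, proves (b). ∎

**Lemma 15.** *After increasing $k_0$, the following holds for all $k\ge k_0$ and $n\ge k/\varepsilon$. At most $2^{N-n^3}$ of the $k$-SAT functions are not tidy, and*
$$G_k(n)\le2^{n+N}(1+2^{-\sqrt n})+2^{N-n^3}.\tag{12}$$

*Proof.* Inequality (12) follows from the first assertion and Lemma 14(a), applied to each centre. We prove the first assertion by induction on $n$, with $k$ fixed. For $n=\lceil k/\varepsilon\rceil$, it follows from Lemma 13 with $c=\varepsilon/2$, together with (10) and Lemma 14(b).

Now let $n$ be larger. For a variable $v$, let $f_v$ be the function of the other $n-1$ variables defined by the implicants of $f$ that avoid $v$. Its implicants are exactly those clauses. Let $J(f)=\{v:f_v\text{ is tidy}\}$.

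Suppose first that $|J(f)|\ge k-4$. Choose a centre for each tidy $f_v$. For $v,v'\in J(f)$, these centres agree at every third variable $x$. Otherwise, the many implicants of $f_v$ that are positive for its centre and involve $x$ but not $v'$ would contradict the tidiness of $f_{v'}$. The centres therefore combine into a single $z$.

Fix $k-4$ members of $J(f)$. A $k$-set either avoids one of them or is among the at most $n^4$ sets containing them all. Hence $\varphi_z(f)\le kn^{50}+n^4\le n^{52}$. By Lemma 14(b), at most $2^{n+N-n^4}$ such functions are not tidy.

Now fix $J$ with $|J|\le k-5$, and let $f$ be uniform among the functions with $J(f)=J$, if there are any. Every clause avoids $n-k$ variables. By (S) and the induction hypothesis, including (12),
$$(n-k)H(f)\le\sum_vH(f_v)\le n\binom{n-1}k+kn-(n-k+5)(n-1)^3.$$
Thus
$$H(f)\le N+n-(1+5/n)(n-1)^3\le N-n^3-n^2.$$
Summing over the at most $2^n$ choices of $J$, and adding the previous case, completes the induction. ∎

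## 7. Completion of the proofs

**Proof of Theorem 1.** For $\varepsilon n\le k\le(1/2-c)n$, apply Section 5 with $\min(c,\varepsilon)$ in place of $c$. For $k\le\varepsilon n$ we have $\lambda=o(1)$ uniformly, and the unate functions give the lower bound. The upper bound is (12) when $k\ge k_0$, and is Theorem A for the finitely many $k<k_0$. ∎

**Proof of Corollary 2.** Part 1 holds because $n+\lambda=o(N)$. The proportion in Part 2 follows from Theorem 1 and the count of unate functions.

For $k/n$ bounded away from $0$ and $1$, Stirling's formula gives
$$\log\lambda=n\big(H(k/n)+k/n-1\big)+\tfrac12\log n+O(1).$$
The function $H(x)+x-1$ vanishes at $\alpha$ and has derivative $\log(2(1-\alpha)/\alpha)$ there. Hence $\lambda(n,\lfloor k^*\rfloor)=\Theta(1)$. Finally, for $k\le n/2$,
$$\frac{\lambda(n,k+1)}{\lambda(n,k)}=\frac{2(n-k+1)^2}{k(n-k+2)}\ge2.$$
So $\lambda\to0$ when $k-k^*\to-\infty$, and $\lambda\to\infty$ when $k-k^*\to+\infty$. ∎
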